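\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Pf}{\mathcal{P}_{\mathrm{f}}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Wobbling with octopi}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The wobbling group of a bounded degree tree, or of a vertex-transitive
graph, acts extensively amenably if and only if the graph is recurrent.
For $\Z^d$ this answers a question of Juschenko and de la Salle and proves
a conjecture of Garban. The proof is an operator comparison, based on the
octopus inequality, in which finitely many permutations replace the
interchange process.
\end{abstract}

\maketitle

\section{Introduction}

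Let $X$ be an infinite connected graph of bounded degree. The permutations
of $X$ that move all vertices a bounded distance form the \emph{wobbling
group} $W(X)$. We study whether its action on $X$ is \emph{extensively
amenable}. This means that, given finitely many such permutations, there is
a random finite set which contains a prescribed vertex and whose law is
almost invariant under each of them. Juschenko and Monod \cite{JM} proved
this for $X=\Z$, and deduced the existence of infinite finitely generated
simple amenable groups. It was later shown to hold on every recurrent graph
\cite{JNS,JS}, with applications to automaton groups and to interval
exchanges \cite{JNS,JMMS}.

Juschenko and de la Salle asked which graphs have this property
\cite[question 1.2]{JS}. They showed that it fails if $X$ contains an
injective Lipschitz image of the binary tree, and left open the case of
$\Z^d$, $d\ge3$. With Matte Bon and Monod they asked whether polynomial
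growth implies extensive amenability, and noted that no counterexample of
uniformly subexponential growth was known \cite[question 1.11]{JMMS}. The
work closest to ours is that of Garban \cite{G}. Using the interchange
process, he showed that a stronger property, diffuse extensive amenability,
fails on every transient graph, and he conjectured that extensive
amenability itself fails on $\Z^d$ for $d\ge3$. The difficulty is that in
the interchange process every edge has its own clock. With finitely many
permutations, infinitely many particles must move in lockstep. (OpenAI's
recent proof that Thompson's group is not amenable also yields a failure of
extensive amenability, see \cite{J,KL}, but on a graph of exponential
growth. That argument is recursive, as is ours. We do not use it.)

Our tool comes from the study of mixing times. Alon and Kozma \cite{AK}
summed the octopus inequality of Caputo, Liggett and Richthammer \cite{CLR}
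over all vertices, and obtained a comparison between the interchange
processes on a graph and on its square. Since this is an inequality in the
group algebra, it holds in every unitary representation. Since its constant
is sharp, it can be repeated through all scales with a total loss of the
form $\prod(1+\epsilon_k)$. We follow the same plan, but what grows from
scale to scale is the number of independent clocks. The summed octopus
inequality is what allows us to reach one clock per edge while losing only
a constant.

We conclude that extensive amenability fails on every bounded degree graph
with a transient subtree. This settles the question for $\Z^d$, for all
Cayley graphs and vertex-transitive graphs, and for all trees of bounded
degree. We also find a finitely generated subgroup of $W(\Z)$ without the
Haagerup property. Transient graphs with no transient subtree do exist
\cite{CFG}, and we do not know whether recurrence is the right criterion
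for them too.

\section{The main estimate}

Write $\Pf(X)$ for the collection of finite subsets of $X$. By an involution
we mean any $s$ with $s^2=1$, and for a finite family $S$ of involutions we
put
\[
\Delta_S=\sum_{s\in S}(1-s).
\]

\begin{defn*}
An action of a group on $X$ is \emph{extensively amenable} if $\Pf(X)$ has
an invariant mean which, for every $x$, gives full weight to the sets
containing $x$.
\end{defn*}

We first state the form of the result which is convenient for applications.

\begin{thm}\label{thm:easy}
Let $X$ be a connected graph of bounded degree with a transient subtree.
There are a vertex $x_0$, a finite family $S$ of involutions in $W(X)$ and
a constant $K$ such that
\begin{equation}\label{eq:hardy}
\sum_{Y\ni x_0}|f(Y)|^2\le K\langle f,\Delta_Sf\rangle
\qquad\forall f\in\ell^2(\Pf(X)).
\end{equation}
In particular, the action of $W(X)$ on $X$ is not extensively amenable.
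\end{thm}

The inequality behind it needs a little more notation. Let $T$ be a tree
with root $o$ and let $F=\{1,\dotsc,6\}$. We think of $T\times F$ as six
layers, and $W(T\times F)$ consists of the permutations which move the first
coordinate a bounded distance. For a permutation $t$ of $T$, let $\hat t$
act as $t$ on layers 1 and 2 and trivially on the others. We identify an
edge with the transposition of its ends, and write
$\nabla_{xy}=1-\widehat{(xy)}$. For a finite subgraph $P$ let
$\Delta_P=\sum_e\nabla_e$, summed over its edges. This is the generator of
the interchange process on $P$.

\begin{thm}\label{thm:main}
Let $T$ be a transient tree of bounded degree. There are a finite family $S$
of involutions in $W(T\times F)$, a constant $K$, and an infinite sequence
of probability measures $\mu_J$ on $T$ with finite disjoint supports, such
that in every unitary representation of $W(T\times F)$
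\[
\sum_x\mu_J(x)\nabla_{ox}\le K\Delta_S\qquad\forall J.
\]
\end{thm}

With the interchange generator of $T$ on the right, this would be a routine
comparison of the type found in \cite{DSC,C}. That generator, however, is
an infinite sum, whereas $\Delta_S\le2|S|$.

Fix a unitary representation. For a vector $f$, a group element $g$ and a
positive operator $H$, write
\[
|g|_f=\|f-gf\|,\qquad\|f\|_H=\langle f,Hf\rangle^{1/2}.
\]
Thus $|g|_f$ is subadditive in $g$, and $|g|_f\le|g|_{f'}+2\|f-f'\|$. For an
involution $s$, let $Q(s)$ be the projection $\frac12(1-s)$. Spectral
projections are denoted by $\one\{\cdot\}$. The letter $C$ denotes
constants larger than 1, not always the same, which depend only on $T$.

Let $s_1,\dotsc,s_k$ be commuting involutions and $N=\sum Q(s_i)$. Then
$Q(s_1\dotsm s_k)=\one\{N\text{ odd}\}$, and $\one\{N=0\}$ is the average
of all subproducts of the $s_i$. Hence
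\begin{equation}\label{eq:parity}
\one\{N=1\}\le Q(s_1\dotsm s_k)\le N,\qquad
\|\one\{N\ge1\}f\|\le\max_I\Big|\prod_{i\in I}s_i\Big|_f.
\end{equation}
So the single permutation $s_1\dotsm s_k$ is as good as the whole sum $N$,
except where $N\ge2$. We need to know that this exception is rare at low
energy, and for this we use the octopus inequality \cite[theorem 2.3]{CLR}.
With equal weights it states that for distinct $x,y_1,\dotsc,y_n$,
\begin{equation}\label{eq:octopus}
n\sum_k\nabla_{xy_k}\ge\sum_{k<l}\nabla_{y_ky_l}.
\end{equation}
It is proved in the regular representation of the symmetric group, so it
holds in all unitary representations.

\begin{lem}\label{lem:square}
For every finite graph $P$ we have $\Delta_P^2\ge\sum\nabla_e\nabla_{e'}$,
the sum being over ordered pairs of disjoint edges.
\end{lem}

(This is the sum of octopi from \cite{AK}, inserted into an expansion of
the square in the manner of Knabe \cite{Kn}. We claim no priority for it.)

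\begin{proof}
For distinct $x,y,z$, multiplying out gives
\[
\nabla_{xy}\nabla_{xz}+\nabla_{xz}\nabla_{xy}
=\nabla_{xy}+\nabla_{xz}-\nabla_{yz}+\sum_\pi\operatorname{sgn}(\pi)\hat\pi,
\]
where $\pi$ runs over the permutations of $\{x,y,z\}$. The last sum is six
times a projection. If $y_1,\dotsc,y_n$ are the neighbours of $x$, then the
pairs of distinct edges meeting at $x$ contribute to $\Delta_P^2$ at least
\[
(n-1)\sum_k\nabla_{xy_k}-\sum_{k<l}\nabla_{y_ky_l}
\stackrel{\eqref{eq:octopus}}{\ge}-\sum_k\nabla_{xy_k}.
\]
Summing over $x$ gives $-2\Delta_P$, which exactly cancels the diagonal
terms $\sum_e\nabla_e^2=2\Delta_P$.
\end{proof}

The next lemma converts such a bound into a comparison with almost no loss,
at the cost of changing the vector. Its second conclusion is a variant of
the detectability lemma of \cite{AALV}.

\begin{lem}\label{lem:filter}
Let $N_s$ be finitely many bounded self-adjoint operators with spectrum in
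$\{0,1,2,\dotsc\}$, let $w_s>0$, and put
\[
H=\sum w_sN_s,\qquad D=\sum w_s\one\{N_s=1\},\qquad
E=\sum w_s\one\{N_s\ge1\}.
\]
Assume that
\begin{equation}\label{eq:pairs}
\sum w_sN_s(N_s-1)\le MH^2.
\end{equation}
Let $0<\eta\le1$ and $\Pi=\one\{H\le\eta^2/M\}$. Then every $f$ satisfies
\[
\|\Pi f\|_H\le\|f\|_D+2\eta\|f\|_E,\qquad
\|f-\Pi f\|\le\frac{2\sqrt M}{\eta}\|f\|_E.
\]
\end{lem}

\begin{proof}
Let $g=\Pi f$, so that $\|g\|_H^2=\sum w_s\langle N_sg,f\rangle$. Split
$N_s$ as $\one\{N_s=1\}+N_s\one\{N_s\ge2\}$ and apply Cauchy-Schwarz to each
part. Since $n^2\le2n(n-1)$ for $n\ge2$, \eqref{eq:pairs} gives
\[
\|g\|_H^2\le\|g\|_D\|f\|_D+\sqrt{2M}\,\|Hg\|\,\|f\|_E.
\]
The first claim follows because $D\le H$ and $\sqrt M\|Hg\|\le\eta\|g\|_H$.

Next let $h=f-\Pi f$ and $u=H^{-1}h$, the inverse being taken on the range
of $1-\Pi$. By \eqref{eq:pairs},
\[
\sum w_s\|N_su\|^2\le M\|Hu\|^2+\|u\|_H^2\le2M\eta^{-2}\|h\|^2.
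\]
Therefore $\|h\|^2=\sum w_s\langle N_su,\one\{N_s\ge1\}f\rangle
\le\sqrt{2M}\eta^{-1}\|h\|\,\|f\|_E$.
\end{proof}

Besides lemma \ref{lem:square} we have one other source for
\eqref{eq:pairs}, which we call the \emph{commuting case}. Suppose
$N_s=\sum_\alpha Q_{s,\alpha}$, where the projections $Q_{s,\alpha}$ and
$Q_{s',\beta}$ commute whenever $\alpha\ne\beta$. Their products are then
positive. With $H_\alpha=\sum_sw_sQ_{s,\alpha}$ we get
\[
H^2\ge\sum_{\alpha\ne\beta}H_\alpha H_\beta\ge\sum_sw_s^2N_s(N_s-1),
\]
so \eqref{eq:pairs} holds with $M=1/\min w_s$.

\subsection*{The permutations}
Let $d$ be the maximal degree of $T$ and $R<\infty$ the effective
resistance from $o$ to infinity. Consider the unit current flow from $o$ to
infinity \cite[chapters 2 and 3]{LP}. It is directed away from $o$. Let
$\theta_e$ be its value on the edge $e$, and $\theta_x$ the current entering
the vertex $x$, with $\theta_o=1$. Its energy is $R$ and the voltages lie
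in $[0,R]$, so
\begin{equation}\label{eq:flow}
\sum_e\theta_e^2=R,\qquad\sum_{e\in\gamma}\theta_e\le R
\quad\text{for every simple path $\gamma$ from $o$.}
\end{equation}
Discard the vertices with $\theta_x=0$ (our permutations will fix them).
Every vertex now has infinitely many descendants.

We cut $T$ into finite subtrees called \emph{pieces}. A piece of
\emph{generation} $j$ has $2^{2^j}$ vertices. It is grown from its root by
repeatedly adding, among the unused children of its vertices, one with the
largest $\theta$. The children left unused at the end are the roots of
pieces of generation $j+1$, the \emph{children} of our piece. We begin at
$o$, in generation $j_0=\max(4,d)$. For a piece $P$, let $r_P$ be its root
and let $T_P$ consist of $r_P$ and all its descendants. Every vertex of a
piece carries at least as much current as the root of any of its children,
so \eqref{eq:flow} gives
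\begin{equation}\label{eq:mass}
\theta_{r_P}\le C\,2^{-2^{j-2}}\qquad\text{for $P$ of generation $j$.}
\end{equation}

List the vertices of each piece so that consecutive ones are at distance at
most 3. (In a depth-first search, list vertices of even depth at their first
visit and the others at their last.) In every piece, let $\beta_0$ exchange
the first vertex with the second, the third with the fourth and so on, and
let $\beta_1$ exchange the remaining consecutive pairs. Then
$\sigma=\beta_0\beta_1$ is a single cycle on each piece. We identify each
piece of generation $j$ with $\Z/2^{2^j}$ so that $\sigma z=z+1$.

A piece of generation $j$ has at most $d2^{2^j}\le2^{2^{j+1}-1}$ children.
Give them distinct names, which are binary words of length $2^{j+1}$ whose
digit number 0 equals 1. For $P$ of generation $j$ and $0\le q<2^i$, let
$\ell_{i,q}(P)$ be digit number $q$ of the name of the ancestor of $P$ in
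generation $i$ if $j_0<i\le j$ (a piece is its own ancestor), and 0 for all
other $i$. Now mark three sets $U,V,L\subset T$. In a piece $P$ of
generation $j$:
\begin{itemize}
\item $U$ consists of the $z\ne0$ with even 2-adic valuation.
\item $V$ is a de Bruijn sequence, that is, $z$ is determined by
$(\one_V(z-y))_{0\le y<2^j}$.
\item $L$ is the union of the residue classes
$z\equiv2^i(2q+1)\pmod{2^{2i+1}}$ over all $(i,q)$ with $\ell_{i,q}(P)=1$.
Different pairs $(i,q)$ give disjoint classes.
\end{itemize}

Let $A$ be the alternating group of $F$. For $a\in A$ and $B\subset T$, let
$a_B$ permute the layers by $a$ above every vertex of $B$, and fix
everything else. Colour the edges of $T$ properly with $d$ colours. Let
$t_i$ be the product of the edges of colour $i$ lying inside pieces, and
$t_i^*$ the product of those joining different pieces. Our family is
$S=S_0\cup S_*$, where
\begin{align*}
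S_0&=\{a_B:a^2=1,\ B\in\{T,U,V,L\}\}
 \cup\{\hat\beta_0,\hat\beta_1,\hat t_1,\dotsc,\hat t_d\},\\
S_*&=\{\hat t_1^*,\dotsc,\hat t_d^*\}.
\end{align*}
If $Y$ is a union of pieces and $s\in S_0$, let $s_Y$ act as $s$ above $Y$
and trivially elsewhere. For $s\in S_*$, define $s_Y$ by keeping only the
edges with both ends in $Y$.

The layers are there for the sake of three identities. The first is
\begin{equation}\label{eq:and}
[a_B,b_{B'}]=[a,b]_{B\cap B'}.
\end{equation}
Since $A$ is perfect and generated by involutions, it makes every
$a_{B\cap B'}$ a word of bounded length in involutions $b_B$ and $b_{B'}$.
This is Barrington's way of computing with commutators \cite{B}. Second, let
$t$ be an involution of $T$, let $B$ be $t$-invariant, and let $t|_B$ be
the restriction of $t$ to $B$, extended by the identity. With $c=(123)$,
\begin{equation}\label{eq:restrict}
\widehat{t|_B}=c_B\,\hat t\,c_B\,\hat t\,c_B.
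\end{equation}
Indeed, above $B$ the right side applies $t$ once on layers $2,3$ and once
on layers $3,1$, and elsewhere it is $\hat t^2=1$. Third, if $t$ is
supported in $Y$ and $u=(135)(246)$, then
\begin{equation}\label{eq:shift}
t\times\mathrm{id}_F=\hat t\,(u_Y\hat t\,u_Y^{-1})(u_Y^2\hat t\,u_Y^{-2}),
\end{equation}
and this element conjugates $a_B$ to $a_{tB}$.

The marks allow short words to tell vertices and subtrees apart. The
resulting estimate loses only a power of $\log|P|$. We state it now and
prove it after the theorem.

\begin{lem}\label{lem:crude}
Let $P$ be a piece of generation $j$. Let $\mathcal B_P$ be the algebra of
subsets of $T_P$ generated by the sets $T_{P'}$, for $P'$ a child of $P$,
and by the single vertices of $P$ and of its children.
\begin{enumerate}
\item If $|s_P|_f\le\eps$ for all $s\in S_0$, then $|a_B|_f\le C^j\eps$ for
all $a\in A$ and $B\subset P$.
\item If $|s_{T_P}|_f\le\eps$ for all $s\in S_0$, then $|a_B|_f\le C^j\eps$
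for all $a\in A$ and $B\in\mathcal B_P$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of theorem \ref{thm:main}]
Put $w_j=2^{-j^3}$, and for a piece $P$ of generation $j$ define
\[
D_P=\sum_{s\in S_0}Q(s_{T_P})+w_j\sum_{s\in S_*}Q(s_{T_P}),\qquad
G_P=\sum_{s\in S_0}Q(s_P).
\]
We start with a single generation. Fix $P$ and a vector $f$, and let
$\eps=\|f\|_{D_P}$. Below $P'$ runs over the children of $P$. The sets $P$
and $T_{P'}$ partition $T_P$, and we call them \emph{blocks}.

For $s\in S_0$ we have $|s_{T_P}|_f\le2\eps$. So clause 2 of lemma
\ref{lem:crude}, with \eqref{eq:and} and \eqref{eq:restrict}, gives
$|s_Y|_f\le C^j\eps$ for every union of blocks $Y$. For $s\in S_*$ we have
$|s_{T_P}|_f\le2\eps/\sqrt{w_j}$. So the restriction of $s_{T_P}$ to any
invariant set in $\mathcal B_P$ moves $f$ by at most $C^j\eps/\sqrt{w_j}$.
These restrictions include all subproducts of the $s_{T_{P'}}$ (remove from
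$T_{P'}$ its root, if $s$ sends the root into $P$). They also include the
single edges from $P$ to its children, so
\begin{equation}\label{eq:joint}
|\hat e|_f\le C^{j^3}\eps\qquad\text{for every edge $e$ joining $P$ to a child.}
\end{equation}

Apply lemma \ref{lem:filter} to $N_s=\sum_YQ(s_Y)$, where $Y$ runs over the
blocks, with weight 1 for $s\in S_0$ and weight $w_{j+1}$ for $s\in S_*$.
We are in the commuting case, with $M=1/w_{j+1}$ and
$H=G_P+\sum_{P'}D_{P'}$. The bounds just obtained and \eqref{eq:parity} give
\[
\|f\|_E^2\le C^j\eps^2,\qquad
\|f\|_D^2\le\eps^2+C^j\frac{w_{j+1}}{w_j}\eps^2.
\]
For the second bound we used $\one\{N_s=1\}\le Q(s_{T_P})$ when $s\in S_0$,
and $\one\{N_s=1\}\le\one\{N_s\ge1\}$ when $s\in S_*$. With $\eta=2^{-j^2}$,
the vector $g=\Pi f$ therefore satisfies
\begin{equation}\label{eq:step}
\|g\|_{G_P}^2+\sum_{P'}\|g\|_{D_{P'}}^2\le(1+C^j2^{-j^2})\eps^2,\qquad
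\|f-g\|\le C^{j^3}\eps.
\end{equation}

We next break $P$ into single edges. Let $N_i=\sum Q(\hat e)$, summed over
the edges of $P$ of colour $i$, and take all weights to be 1, so that
$H=\frac12\Delta_P$. Edges of the same colour are disjoint, and all the
products in lemma \ref{lem:square} are positive. Hence \eqref{eq:pairs}
holds with $M=1$. By \eqref{eq:parity} we have $D\le G_P$. Clause 1 of lemma
\ref{lem:crude}, with \eqref{eq:restrict} and \eqref{eq:parity}, gives
$\|g\|_E\le C^j\|g\|_{G_P}$. Lemma \ref{lem:filter}, applied to $g$ with the
same $\eta$, produces a vector $h$ with
\begin{equation}\label{eq:edges}
\sum_{e\subset P}|\hat e|_h^2=4\|h\|_H^2\le C\|g\|_{G_P}^2,\qquad
\|f-h\|\le C^{j^3}\eps.
\end{equation}

Now we iterate. Given any vector $f$, set $f_P=f$ for the piece containing
$o$. Once $f_P$ is defined, let $\eps_P=\|f_P\|_{D_P}$, let $g_P$ and $h_P$
be the vectors constructed from $f_P$ above, and set $f_{P'}=g_P$ for all
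children $P'$. The product $\prod_j(1+C^j2^{-j^2})$ converges, so induction
on \eqref{eq:step} gives, for every $j$,
\begin{equation}\label{eq:total}
\sum_{P\text{ of generation}<j}\|g_P\|_{G_P}^2
+\sum_{P\text{ of generation }j}\eps_P^2\le C\|f\|_{\Delta_S}^2.
\end{equation}

For $J>j_0$, let $\mu_J$ give mass $\theta_x$ to each root $x$ of a piece of
generation $J$. These are probability measures with finite disjoint
supports. Fix such an $x$ and let $P_{j_0},\dotsc,P_J$ be the pieces met on
the way from $o$ to $x$. Let $r_j$ be the root of $P_j$, let $p_j\in P_j$ be
the parent of $r_{j+1}$, and let $\gamma_j$ be the path from $r_j$ to $p_j$.
By \eqref{eq:step} and \eqref{eq:edges}, both $f_{P_j}$ and $h_{P_j}$ are
within
\[
\kappa_j=\sum_{j\le i<J}C^{i^3}\eps_{P_i}
\]
of the vector $\phi=f_{P_J}$. For distinct $y_0,\dotsc,y_k$, the
transposition $(y_0y_k)$ is a word in which each $(y_{i-1}y_i)$ appears at
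most twice. This and \eqref{eq:joint} give
\[
\big|\widehat{(r_jp_j)}\big|_\phi\le2\kappa_j
 +2\sum_{e\in\gamma_j}|\hat e|_{h_{P_j}},\qquad
\big|\widehat{(p_jr_{j+1})}\big|_\phi\le3\kappa_j.
\]
Use the same word for the sequence $r_{j_0},p_{j_0},r_{j_0+1},\dotsc,r_J$,
omitting repetitions, and then replace $\phi$ by $f$. After enlarging $C$,
\begin{equation}\label{eq:chain}
\big|\widehat{(ox)}\big|_f\le\sum_{j\le J}C^{j^3}\eps_{P_j}
+4\sum_{j<J}\sum_{e\in\gamma_j}|\hat e|_{h_{P_j}}.
\end{equation}

It remains to square and average over $x\sim\mu_J$. The path to $x$ meets a
given piece $P$ with probability at most $\theta_{r_P}$, and a given edge
$e$ with probability at most $\theta_e$. For the first sum, Cauchy-Schwarz
with weights $2^{-j}$, followed by \eqref{eq:mass} and \eqref{eq:total},
gives
\begin{equation}\label{eq:errors}
\mathbb E\Big(\sum_{j\le J}C^{j^3}\eps_{P_j}\Big)^2
\le\sum_jC^{j^3}2^{-2^{j-2}}\|f\|_{\Delta_S}^2\le C\|f\|_{\Delta_S}^2.
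\end{equation}
For the second, Cauchy-Schwarz with weights $\theta_e$ and \eqref{eq:flow}
give
\[
\mathbb E\Big(\sum_{j<J}\sum_{e\in\gamma_j}|\hat e|_{h_{P_j}}\Big)^2
\le R\,\mathbb E\sum_{j<J}\sum_{e\in\gamma_j}
 \frac{|\hat e|_{h_{P_j}}^2}{\theta_e}
\le R\sum_P\sum_{e\subset P}|\hat e|_{h_P}^2,
\]
which is at most $C\|f\|_{\Delta_S}^2$ by \eqref{eq:edges} and
\eqref{eq:total}. Since
$|\widehat{(ox)}|_f^2=2\langle f,\nabla_{ox}f\rangle$, the theorem follows
from \eqref{eq:chain}.
\end{proof}

For lemma \ref{lem:crude} we must pass from a few sets to the whole algebra
they generate. Bounds of this type are known for powers of special linear
groups, through relative property (T), see Kassabov \cite{K}. Gap
amplification through direct powers also appears in \cite{RSW}. Here it is
quickest to argue by repeated doubling.

\begin{lem}\label{lem:algebra}
Let $B_1,\dotsc,B_m\subset Y\subset T$. Assume $|a_B|_f\le\eps$ for all
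$a\in A$ and $B\in\{Y,B_1,\dotsc,B_m\}$. Then $|a_B|_f\le Cm^4\eps$ for all
$a\in A$ and all $B$ in the algebra of subsets of $Y$ generated by the $B_i$.
\end{lem}

\begin{proof}
Let $s$ run over the at most $Cm$ involutions $a_B$ in the hypothesis. For
$v\in\{0,1\}^k$, $0\le k\le m$, let $Y_v$ be the set of $x\in Y$ with
$\one_{B_i}(x)=v_i$ for all $i\le k$. Let $s_v$ be the restriction of $s$
to $Y_v$, and let $D_v=\sum_sQ(s_v)$.

For $k<m$, apply the commuting case of lemma \ref{lem:filter} to
$N_s=Q(s_{v0})+Q(s_{v1})$, with all weights 1. Here $D=D_v$, and $H$ is
$H_v=D_{v0}+D_{v1}$. By \eqref{eq:and}, each $s_{v1}$ is a word of bounded
length in the restrictions to $Y_v$, and so is $s_{v0}=s_vs_{v1}$. Hence
$E\le H_v\le CmD_v$. Taking $\eta=m^{-3/2}$, we get a spectral projection
$\Pi_v$ of $H_v$ such that for all $g$
\[
\|\Pi_vg\|_{H_v}\le(1+C/m)\|g\|_{D_v},\qquad
\|g-\Pi_vg\|\le Cm^2\|g\|_{D_v}.
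\]
Define $f_0=f$, $f_{k+1}=\prod_{|v|=k}\Pi_vf_k$ and
$\eps_k^2=\sum_{|v|=k}\|f_k\|_{D_v}^2$. Operators belonging to different
words of the same length commute. Therefore
$\|f_{k+1}\|_{H_v}\le\|\Pi_vf_k\|_{H_v}$ and $1-\prod\Pi_v\le\sum(1-\Pi_v)$,
which gives
\[
\eps_{k+1}\le(1+C/m)\eps_k,\qquad\|f_{k+1}-f_k\|\le Cm^2\eps_k.
\]
As $\eps_0\le C\sqrt m\,\eps$, we get $\eps_m\le C\sqrt m\,\eps$ and
$\|f-f_m\|\le Cm^4\eps$. Any $B$ in the algebra is a union of sets $Y_v$
with $|v|=m$. If $a$ is an involution, \eqref{eq:parity} gives
$Q(a_B)\le\sum_{|v|=m}D_v$, so $|a_B|_{f_m}\le2\eps_m$. The lemma follows,
since involutions generate $A$.
\end{proof}

\begin{proof}[Proof of lemma \ref{lem:crude}]
Let $Y=P$ for clause 1 and $Y=T_P$ for clause 2, and replace $U,V,L$ by
their intersections with $Y$. Define the \emph{cost} of $B\subset Y$ as the
maximum over $a\in A$ of the word length of $a_B$ in the elements $s_Y$,
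$s\in S_0$. The sets $Y,U,V,L$ have bounded cost. Taking a complement adds
at most $C$ to the cost. By \eqref{eq:and}, an intersection of two sets
costs at most $C$ times the larger of their costs. By \eqref{eq:shift} for
$\beta_0$ and $\beta_1$, replacing $B$ with $\sigma^yB$ adds at most $Cy$.
In view of lemma \ref{lem:algebra}, it suffices to find at most $C^j$ sets,
each of cost at most $C^j$, whose algebra contains the sets we need.

For clause 1 take $\sigma^yV$, $0\le y<2^j$. These separate the points of
$P$.

For clause 2, note that every piece in $Y$ has length divisible by
$2^{2j+6}$, because $j\ge4$. Let $Z_k$ be the set of vertices of $Y$ with
$z\equiv0\pmod{2^k}$. Let $U_k=U$ for even $k$ and $U_k=Y\setminus U$ for
odd $k$. Then $Z_0=Y$ and, for $k\le2j+4$,
\[
Z_{k+1}=Z_k\setminus\big(U_k\cap\sigma^{2^{k+1}}U_k\big).
\]
Indeed, if $z$ has valuation $k$ then so does $z-2^{k+1}$, and both lie in
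$U_k$. If $z\in Z_{k+1}$ then one of the two has valuation exactly $k+1$,
and does not lie in $U_k$. By induction $Z_k$ costs at most $C^{k+1}$.

For $i\in\{j+1,j+2\}$, let $L_{i,q}$ be the union of the pieces in $Y$ with
$\ell_{i,q}=1$. By the definition of $L$,
\[
L_{i,q}=\bigcup_{0\le y<2^{2i+1}}
\sigma^y\big(L\cap\sigma^{2^i(2q+1)}Z_{2i+1}\big).
\]
This union is disjoint, and cost is subadditive on disjoint unions, so
$L_{i,q}$ costs at most $C^j$. We take the sets $L_{j+1,q}$ and $\sigma^qV$
for $0\le q<2^{j+1}$, together with $L_{j+2,0}$. Their algebra contains
$P=Y\setminus L_{j+1,0}$. It contains each $T_{P'}$, because the children
have distinct names, and each $P'=T_{P'}\setminus L_{j+2,0}$. Finally, the
shifts of $V$ separate the points within $P$ and within each $P'$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:easy}]
Root a transient subtree of $X$ and delete its vertices with finitely many
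descendants. What remains is transient. Working away from the root, cut it
into connected cells of six vertices each. Contracting the cells gives a
tree $T$ of bounded degree, which is transient by Rayleigh's monotonicity.
Numbering the vertices of each cell identifies $T\times F$ with a subset of
$X$, and $W(T\times F)$ with a subgroup of $W(X)$.

Let $x_0=(o,1)$ and apply theorem \ref{thm:main} in $\ell^2(\Pf(X))$. We may
assume that $f$ has finite support. If $J$ is large and $\mu_J(x)>0$, no set
in the support of $f$ contains $(x,1)$. So $f$ vanishes at $\widehat{(ox)}Y$
whenever $x_0\in Y$, and hence
$|\widehat{(ox)}|_f^2\ge\sum_{Y\ni x_0}|f(Y)|^2$. This proves
\eqref{eq:hardy}.

Suppose an $S$-invariant mean gave full weight to the sets containing
$x_0$. Day's convexity argument would give probability measures $p$ on these
sets with $\max_s\|p-sp\|_1$ arbitrarily small. Then $f=\sqrt p$ satisfies
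$|s|_f^2\le\|p-sp\|_1$, contradicting \eqref{eq:hardy}.
\end{proof}

\section{Corollaries}

\subsection{Recurrence and extensive amenability}

We need two known results. The first is that $W(X)$ acts extensively
amenably whenever $X$ is a recurrent connected graph of bounded degree
\cite{JNS}, \cite[theorem 1.4]{JS}. The second is that every transient,
locally finite, connected vertex-transitive graph has a transient subtree.
Indeed, such a graph grows at least cubically, so finite sets satisfy
$|\partial Y|\ge c|Y|^{2/3}$, and Thomassen \cite{T} showed that this
inequality yields a transient subtree. This deduction is recorded, with
references, in the appendix to \cite{CFG} by Pete and Ray. With theorem
\ref{thm:easy} we obtain the following.

\begin{cor}
Let $X$ be a tree of bounded degree, or a locally finite connected
vertex-transitive graph. Then $W(X)$ acts extensively amenably on $X$ if and
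only if $X$ is recurrent. In particular, $W(\Z^d)$ acts extensively amenably
on $\Z^d$ if and only if $d\le2$.
\end{cor}

By Varopoulos' theorem \cite[theorem 3.24]{W}, the finitely generated groups
whose Cayley graphs have this property are therefore exactly the finite ones
and those which are virtually $\Z$ or virtually $\Z^2$. The next corollary
answers \cite[question 1.11]{JMMS} in the negative.

\begin{cor}
For every $\delta>0$ there is a transitive action of a finitely generated
group which is not extensively amenable, and whose Schreier graph has growth
$O(r^2\log^{1+\delta}r)$.
\end{cor}

\begin{proof}
Let $X$ be a spherically symmetric tree of degree at most 3 whose sphere of
radius $r$ has size of order $r\log^{1+\delta}r$. The reciprocals of these
sizes are summable, so $X$ is transient. Let the group generated by $S$ act
on the orbit of $x_0$, and restrict \eqref{eq:hardy} to subsets of this
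orbit.
\end{proof}

One cannot take $\delta=0$, since the Schreier graph would then be recurrent
by the Nash-Williams criterion.

\subsection{Inverted orbits}

For a random walk $g_n=s_n\dotsm s_1$ on $W(X)$, the \emph{inverted orbit}
$O_n=\{g_k^{-1}x_0:0\le k\le n\}$ is the set of particles which visit $x_0$
by time $n$. Garban \cite{G} proved that $\mathbb E\,2^{-|O_n|}$ decays
exponentially for certain symmetric step distributions built from the
interchange process. His result covers all transient graphs of bounded
degree, and in this respect it is stronger than ours: we need a tree so that
different blocks carry separate parts of the flow. In return, our step
distribution has finite support.

\begin{cor}
Let $X$, $x_0$ and $S$ be as in theorem \ref{thm:easy}. Let the steps be
independent, each equal to the identity with probability $\frac12$ and
otherwise uniform in $S$. Then $\mathbb E\,2^{-|O_n|}\le e^{-cn}$ for some
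$c>0$.
\end{cor}

\begin{proof}
We use the lamplighter interpretation of \cite{JMMS}. On $\ell^2(\Pf(X))$,
one step of the walk is the positive operator $\Gamma=1-\Delta_S/(2|S|)$.
Let $\Lambda$ be the projection which averages over whether $x_0$ belongs to
the set. Alternating the two randomises exactly the particles of $O_n$, so
$\mathbb E\,2^{-|O_n|}=\langle\delta_\emptyset,
(\Lambda\Gamma\Lambda)^n\delta_\emptyset\rangle$ for $n\ge1$. If
$f=\Lambda f$, the left side of \eqref{eq:hardy} is $\frac12\|f\|^2$. Hence
$\|\Lambda\Gamma\Lambda\|\le1-1/(4K|S|)$.
\end{proof}

\subsection{The Haagerup property}

So far we have used only one representation. Having all of them gives
information even about recurrent graphs. A countable group has the
\emph{Haagerup property} if it has a unitary representation with almost
invariant unit vectors, all of whose matrix coefficients vanish at infinity.
A familiar obstruction is an infinite subgroup with property (T), and
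$W(\Z^d)$ has no such subgroup \cite[\S4]{JS}.

\begin{cor}
For every infinite connected graph $X$ of bounded degree, and in particular
for $X=\Z$, the group $W(X)$ has a finitely generated subgroup without the
Haagerup property.
\end{cor}

\begin{proof}
Carry out the construction of \S2 on the binary tree, and remove all the
$\hat t_i$ and $\hat t_i^*$ from $S$. Call the remaining family $S'$ and the
group it generates $G$. Lay the pieces one after another along a ray in $X$,
each in the order used to define $\beta_0$ and $\beta_1$, with the six
copies of each vertex adjacent. This embeds $G$ in $W(X)$.

The proof of lemma \ref{lem:crude} does not use the removed permutations,
and the proofs of \eqref{eq:step}, \eqref{eq:total} and \eqref{eq:errors}
remain valid when the terms involving them are omitted. All the elements
that then occur are words in $S'$, by induction on the generation. So these
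estimates hold in every unitary representation of $G$. Fix $a\ne1$ in $A$.
For the root $x$ of a piece $P_J$, clause 2 of lemma \ref{lem:crude} and
\eqref{eq:step} give
\[
|a_{\{x\}}|_f\le C^J\eps_{P_J}+2\|f-f_{P_J}\|
\le\sum_{j\le J}C^{j^3}\eps_{P_j}.
\]
By \eqref{eq:errors},
\[
\sum_x\mu_J(x)\,|a_{\{x\}}|_f^2\le C\langle f,\Delta_{S'}f\rangle
\qquad\forall J.
\]
The $a_{\{x\}}$ are distinct elements of $G$. If the matrix coefficients
vanish at infinity, the left side tends to $2\|f\|^2$ as $J\to\infty$. Such
a representation therefore has no almost invariant unit vectors.
\end{proof}

\end{document}
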